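# The Gevrey smoothing conjecture for the homogeneous Boltzmann equation: a proof for s ≤ 1/2 and counterexamples for s > 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Gevrey smoothing conjecture asserts that weak solutions of the homogeneous non-cutoff Boltzmann equation, with angular singularity of order $s$, belong to $G^{1/(2s)}$ at positive times. We prove it for hard potentials when $s\le 1/2$, and for Maxwellian molecules for all $s$. For every $s>1/2$ we disprove it. In that range all hard-potential solutions become analytic, but we construct solutions that start from a sum of two Maxwellians and are not entire at any positive time.

## 1. Introduction

Consider $\partial_tf=Q(f,f)$ on $\mathbb R^3$, where
$$Q(g,h)(v)=\int_{\mathbb R^3}\int_{S^2}B\,\big[g(v_*')h(v')-g(v_*)h(v)\big]\,d\sigma\,dv_*,\qquad v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma .$$
Here $B=|v-v_*|^\gamma b(\cos\theta)$ with $0\le\gamma\le1$, and $\theta$ is the angle between $\sigma$ and $v-v_*$. The function $b$ is supported in $0<\theta\le\pi/2$ and satisfies $b\asymp\theta^{-2-2s}$ there, with $0<s<1$. We assume that $\theta^{2+2s}b$ has a limit at $0$. Angular integrals are understood as limits of integrals over $\theta>\delta$.

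Weak solutions are taken in Villani's sense [2, Definition 1.1]. The datum $f_0\ge0$ has finite mass, energy and entropy. The solution is nonnegative, is continuous in time as a distribution, and has a moment of order $2+\gamma$ that is locally integrable in time. It conserves mass, momentum and energy, and $\int f\log f\le\int f_0\log f_0$. We normalize the mass to $1$.

Write $\hat f(\xi)=\int e^{-iv\cdot\xi}f\,dv$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. A function belongs to $G^\nu$ if $e^{c|\xi|^{1/\nu}}\hat f\in L^2$ for some $c>0$. The following conjecture is stated by Barbaroux, Hundertmark, Ried and Vugalter [3], who refer to Desvillettes and Wennberg.

**Conjecture (Gevrey smoothing).** Every weak solution with finite initial mass, energy and entropy belongs to $G^{1/(2s)}$ for all $t>0$.

### Previous results

- For $\gamma=0$, the conjecture is proved in [3] for $s\le\log(9/5)/\log2\approx0.848$. For larger $s$, that paper needs additional moments, whose order tends to infinity as $s\to1$.
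- For $\gamma>0$, Alexandre, Morimoto, Ukai, Xu and Yang [2] proved that weak solutions become Schwartz functions.
- Zhang and Yin [13], following Morimoto and Ukai [12], obtained $G^{1/(2s)}$ for smooth solutions with Gaussian decay, when $s<1/2$ and $|\gamma+2s|<1$.
- For the inhomogeneous equation, Chen, Li and Xu [5] and Li, Liu and Wang [11] obtained the index $\max\{1,1/(2s)\}$ for small Gaussian-weighted perturbations of a Maxwellian. He, Ji and Li [10] treat large data with Gaussian decay for soft potentials, and remark that their method applies to $0\le\gamma\le1$.
- For $\gamma+2s<0$, slowly decaying data can give only finite smoothing (He and Ji [9]). We do not consider soft potentials.

In [10, 11] it is suggested heuristically that analyticity may be optimal, because a linear toy model has the non-entire coefficient $\langle v\rangle^\gamma$. In the Boltzmann equation, however, the corresponding coefficient $f*|v|^\gamma$ is as regular as $f$, and Maxwellians are entire solutions. I know of no earlier proof of an obstruction.

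### New results

**Theorem A.** Let $\gamma=0$ and $0<s<1$. Every weak solution satisfies, for some $c>0$,
$$|\hat f(t,\xi)|\le \exp\big(-c\min(t,1)|\xi|^{2s}\big)\qquad(t\ge 0,\ |\xi|\ge1).$$

**Theorem B.** Let $0<\gamma\le1$ and $0<s<1$. Every weak solution belongs to $G^\nu$, with $\nu=\max\{1,1/(2s)\}$, for all $t>0$.

Let $M_T(v)=(\pi T)^{-3/2}e^{-|v|^2/T}$.

**Theorem C.** Let $\frac12\le s<1$, $0<\gamma<2-2s$, and $b=(\sin\theta)^{-2-2s}$ on $(0,\pi/2]$. Let $f_0=\int M_T\,d\mu_0(T)$, where $\mu_0$ is a compactly supported probability measure on $(0,1]$ that is not a point mass. An example is $f_0=\frac12(M_{1/2}+M_1)$.

There is a positive solution $f\in C^1([0,\infty);\mathcal S)$ with this datum, which is also a weak solution, such that for every $t>0$
$$\hat f(t,\xi)\ge e^{-C_t\langle\xi\rangle}\qquad(\xi\in\mathbb R^3).$$
Consequently $f(t)$ has no entire extension and lies in no $G^\nu$ with $\nu<1$.

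Thus, over the kernels considered here, **the conjecture holds for a given $s$ if and only if $s\le1/2$.** In particular it holds for all hard inverse-power potentials, for which $s<1/4$. Theorem C concerns one angular kernel for each $s$, and requires $\gamma+2s<2$. For other hard-potential kernels with $s>1/2$, we prove analyticity but do not decide whether it is optimal.

### Method

We adapt the idea that Erdoğan, Hundertmark and Lee [8] used for dispersion managed solitons. A subadditive exponential weight passes through a multilinear interaction with a constant independent of the weight. A continuity argument then traps the weighted norm.

For $\gamma=0$, frequencies interact through $|\xi|^2=|\xi^+|^2+|\xi^-|^2$. We therefore use their weight $y/(1+y)$ in the variable $y=|\xi|^2$, and its *strict* subadditivity supplies the dissipation. Concave weights were used to propagate Gevrey regularity in [6].

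For $\gamma>0$ only the relation $\xi=\xi_1+\xi_2$ survives, and $|\xi|^{1/\nu}$ is subadditive exactly when $\nu\ge1$. This leads to Theorem B. Theorem C shows that this barrier is real. Its proof rests on the fact that, for the stated kernels, the flow can be run inside the set of positive mixtures of Maxwellians.

## 2. Proof of Theorem A

Put $y=|\xi|^2$ and $W(y)=y/(1+y)$. There is $k>0$ such that
$$|\hat f(t,\xi)|\le e^{-3kW(y)}\quad\text{for all }t,\xi. \tag{2.1}$$
We recall the argument from [1]. For a suitable phase $\vartheta$,
$$1-|\hat f|=\int f\,(1-\cos(v\cdot\xi+\vartheta))\,dv.$$
A fixed ball carries half the mass. The part of this ball where $v\cdot\xi+\vartheta$ is within $\delta\min(1,|\xi|)$ of $2\pi\mathbb Z$ has volume $O(\delta)$. By the entropy bound, it carries mass at most $1/4$ for a small fixed $\delta$. This gives (2.1).

Bobylev's identity [4, 1] reads
$$\partial_t\hat f(\xi)=\int b\,\big[\hat f(\xi^+)\hat f(\xi^-)-\hat f(\xi)\big]d\sigma,\qquad \xi^\pm=\tfrac12(\xi\pm|\xi|\sigma),$$
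where $\theta$ is now the angle between $\xi$ and $\sigma$. The function $\hat f$ is jointly continuous and bounded in $C^2_\xi$. The right side is therefore continuous, and the identity holds pointwise. With $x=\sin^2(\theta/2)$ we have $|\xi^-|^2=xy$ and $|\xi^+|^2=(1-x)y$.

For $0<a\le k/2$, $\varepsilon>0$ and $0\le t\le1$, set
$$F(t,y)=kW(y)+at\big((1+y)^s-1\big)-\varepsilon y .$$
We claim that $|\hat f|\le e^{-F}$ if $a$ is small, independently of $\varepsilon$.

For $y\le1$ the claim follows from (2.1), because $F\le 2kW$ there. For $y\ge1$ the inequality is strict at $t=0$. It is also strict for large $y$, where $F<0$. If the claim fails, there are thus a first time $t>0$ and a point with $y\ge1$ at which equality holds. At that point
$$\partial_t|\hat f|\ge-(\partial_tF)e^{-F}\ge-ay^se^{-F}.$$
On the other hand, Bobylev's identity gives
$$\partial_t|\hat f|\le-e^{-F}\int b\,(1-e^{-\Delta})\,d\sigma,\qquad \Delta=F(t,xy)+F(t,(1-x)y)-F(t,y).$$
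By concavity, $\Delta\ge k[W(xy)+W((1-x)y)-W(y)]\ge0$.

The quantity $W(p)+W(q)-W(p+q)$ increases in each variable, and equals $1/15$ at $p=q=1/4$. So $\Delta\ge k/15$ for $1/(4y)\le x\le1/(2y)$. These angles have $b\,d\sigma$-measure at least $cy^s$. This is a contradiction if $a<c(1-e^{-k/15})$.

Letting $\varepsilon\to0$ proves the theorem for $t\le1$. For $t>1$, restart at time $t-1$, using that (2.1) is uniform in time. ∎

## 3. Proof of Theorem B

Write $\|\cdot\|$ for the $L^2$ norm, and put $\rho=\langle v\rangle^{\gamma/2}$. We use two published facts about a weak solution $f$ with $0<\gamma\le1$.

**(F1)** $f\in L^\infty([t_0,t_1];\mathcal S)$ whenever $0<t_0<t_1$. This is [2, Theorem 1.2], combined with Wennberg's moment production theorem as explained there.

**(F2)** For $h\in\mathcal S$, uniformly in $t$, we have $-\langle Q(f(t),h),h\rangle\ge c\|\rho h\|_{H^s}^2-C\|\rho h\|^2$ [2, Proposition 2.1].

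The map $Q:\mathcal S\times\mathcal S\to\mathcal S$ is continuous, so (F1) gives $f\in C^1((0,\infty);\mathcal S)$. The functions $g,h,\phi$ below are real Schwartz functions.

Since Gaussian decay is not available, we need upper and lower bounds for $Q$ in the same norm, with no loss of weight.

### 3.1. The Dirichlet forms

Write $a=v_*$, $x=\sin^2(\theta/2)$ and $h'=h(v')$. Then
$$v'=(1-x)v+xa+\sqrt{x(1-x)}\,|v-a|\,\omega ,$$
where $\omega$ is a unit vector orthogonal to $v-a$. Let $\operatorname{Av}$ denote the average over $\omega$. For fixed $\theta$, polar coordinates give
$$\int\operatorname{Av}F(v')\,dv=\cos^{-3}(\theta/2)\int F,\qquad\int\operatorname{Av}F(v')\,da=\sin^{-3}(\theta/2)\int F. \tag{3.1}$$
Moreover,
$$\langle v'\rangle^2=(1-x)\langle v\rangle^2+x\langle a\rangle^2+2\sqrt{x(1-x)}\,|v-a|\,v\cdot\omega,\qquad |v-a||v\cdot\omega|\le|v||a|. \tag{3.2}$$
It follows that
$$|\langle v'\rangle-\langle v\rangle|\le x\langle v\rangle+\sqrt x\langle a\rangle. \tag{3.3}$$

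For fixed $a$, define
$$L_a\phi=\int B(\phi'-\phi)\,d\sigma,\qquad E_a(h)=\iint B(h'-h)^2d\sigma\,dv,$$
$$N_a(h)^2=E_a(h)+\big\||v-a|^{\gamma/2}h\big\|^2 .$$
Then $\langle Q(g,h),\phi\rangle=\int g(a)\langle h,L_a\phi\rangle\,da$. Let $E_a^0$ denote $E_a$ with $\gamma=0$.

**Lemma 1.** We have $|\langle h,L_a\phi\rangle|\lesssim N_a(h)N_a(\phi)$ and
$$-\langle h,L_ah\rangle=\tfrac12E_a(h)-C\big\||v-a|^{\gamma/2}h\big\|^2. \tag{3.4}$$
For fixed $\chi\in C_c^\infty$, we also have $E_0^0(\chi h)\lesssim\|h\|_{H^s}^2$.

*Proof.* Translate so that $a=0$. Put $\kappa=(3+\gamma)/2$ and $\lambda=\cos(\theta/2)$. The map $h\mapsto e^{\kappa r}h(e^rn)$ is unitary from $L^2(|v|^\gamma dv)$ to $L^2(\mathbb R\times S^2)$.

Take the Fourier transform in $r$, with dual variable $\tau$, and expand in spherical harmonics of degree $l$. By the Funk–Hecke formula, $h\mapsto\operatorname{Av}h'$ becomes multiplication by $\lambda^{-\kappa+i\tau}P_l(\lambda)$, where $P_l$ is the Legendre polynomial. The forms $\langle h,L_0\phi\rangle$ and $E_0$ therefore have the multipliers
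$$p=\int b\,\big(\lambda^{-\kappa+i\tau}P_l(\lambda)-1\big)d\sigma,\qquad e=-2\operatorname{Re}p+\int b\,(\lambda^{-2\kappa}-1)\,d\sigma\ \ge0 .$$
The last integral is finite, which proves (3.4).

Set $q=\int b\,\big(1-\cos(\tau\log\lambda)P_l(\lambda)\big)d\sigma\ge0$. Since $\lambda^{-\kappa}=1+O(\theta^2)$ and $|P_l|\le1$, we have $-\operatorname{Re}p=q+O(1)$ and $1+e\asymp1+q$. Also
$$|\operatorname{Im}p|\lesssim\int b\min(1,|\tau|\theta^2)\,d\sigma\lesssim|\tau|^s\lesssim1+q .$$
For the last step, when $|\tau|$ is large, restrict the integral defining $q$ to $\frac12\le|\tau\log\lambda|\le1$. Thus $|p|\lesssim1+e$, and Cauchy–Schwarz gives the first claim.

Finally take $\gamma=0$. The bound $1-P_l(\lambda)\lesssim l^2\theta^2$ gives $e\lesssim\Lambda^{2s}$, where $\Lambda^2=1+\tau^2+l(l+1)$. We have $\|\Lambda h\|\lesssim\|h\|+\||v|\nabla h\|$. Interpolating the map $h\mapsto\chi h$ between $L^2$ and $H^1$ proves the last claim. ∎

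Define $[h]^2=E_0^0(\rho h)+\|\rho h\|_{H^s}^2$.

**Lemma 2.** We have $N_a(h)\lesssim\langle a\rangle^{3/2}[h]$ and $-\langle Q(f(t),h),h\rangle\ge c[h]^2-C\|\rho h\|^2$.

*Proof.* As in [1], Bobylev's identity and (3.1) give
$$E^0_a(h)=(2\pi)^{-3}\iint b\,\big|e^{-ia\cdot\xi^-}\hat h(\xi^+)-\hat h(\xi)\big|^2d\sigma\,d\xi .$$
Since $|e^{-ia\cdot\xi^-}-1|\lesssim\min(1,\theta|a||\xi^+|)$, it follows that
$$|E_a^0(h)^{1/2}-E_0^0(h)^{1/2}|\lesssim|a|^s\|h\|_{H^s}.$$

By (3.3) and $x\le\frac12$, we have $\langle v\rangle\lesssim\langle a\rangle\langle v'\rangle$, and then $|\rho'-\rho|\lesssim\theta\langle a\rangle\rho'$. Put $S_a(h)=\iint b\,\rho^2(h'-h)^2d\sigma\, dv$. The identity $(\rho h)'-\rho h=\rho(h'-h)+(\rho'-\rho)h'$ now yields
$$\big|S_a(h)^{1/2}-E_0^0(\rho h)^{1/2}\big|\lesssim\langle a\rangle\|\rho h\|_{H^s}. \tag{3.5}$$
Since $|v-a|^\gamma\le\langle a\rangle\rho^2$, the first claim follows.

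Choose a ball that carries half the mass of $f(t)$ for all $t$. For $a$ in this ball, $\rho^2\lesssim|v-a|^\gamma+1_{|v-a|\le1}$. Because $|v'-a|\le|v-a|$, the last part of Lemma 1 gives $S_a(h)\lesssim E_a(h)+\|h\|_{H^s}^2$. By (3.5),
$$[h]^2\lesssim E_a(h)+\|\rho h\|_{H^s}^2.$$
Integrate against $f(t,a)$ over the ball, and use (3.4) and (F2). ∎

### 3.2. Polynomial weights

Put $w=\langle v\rangle^6$ and define
$$\|h\|_X=\|wh\|,\qquad \|h\|_Z=\|\rho wh\|,\qquad\|h\|_Y=[wh].$$
Thus $\|h\|_X\le\|h\|_Z\le\|h\|_Y$. Let $\mathcal T(g,h,\phi)=\langle Q(g,h),w^2\phi\rangle$.

**Lemma 3.** Locally uniformly in $t>0$,
$$|\mathcal T(g,h,\phi)|\lesssim\big(\|g\|_X\|h\|_Y+\|g\|_Z\|h\|_X\big)\|\phi\|_Y,$$
$$\mathcal T(f(t),h,h)\le-c\|h\|_Y^2+C\|h\|_Z^2 .$$

*Proof.* With $\Phi=w\phi$, we have
$$\mathcal T(g,h,\phi)=\langle Q(g,wh),\Phi\rangle+I,\qquad I=\iiint B\,g(a)h(v)(w'-w)\Phi' .$$
Note that $\|\langle a\rangle^4g\|_{L^1}\lesssim\|g\|_X$. By Lemmas 1 and 2, both claims follow once we show
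$$|I|\lesssim(\|g\|_X\|h\|_Z+\|g\|_Z\|h\|_X)\|\phi\|_Y .$$

*The region $\theta\langle a\rangle\le\langle v\rangle$.* Here $\langle v'\rangle\lesssim\langle v\rangle$. Taylor expansion of the cube of (3.2) gives
$$|w'-w|\lesssim\theta\langle a\rangle w,\qquad|\operatorname{Av}(w'-w)|\lesssim\theta^2\langle a\rangle^2w .$$
Write $\Phi'=(\Phi'-\Phi)+\Phi$. Use the first bound on the first term and the second bound on the second. By Cauchy–Schwarz, this region contributes at most
$$C\int|g(a)|\langle a\rangle^2\big\||v-a|^{\gamma/2}wh\big\|N_a(\Phi)\,da\lesssim\|g\|_X\|h\|_Z\|\phi\|_Y .$$

*The region $\theta\langle a\rangle>\langle v\rangle$.* Here $|w'-w|\lesssim\theta^6w(a)$. Also $|v-a|\lesssim\langle a\rangle$ and $|v-a|\lesssim\theta^{-1}|v'-v|$, so
$$|v-a|^\gamma\lesssim\theta^{-1/2}\rho(a)\rho(v)\rho(v').$$
Apply Cauchy–Schwarz in $(a,\omega)$ and the second formula in (3.1), a standard device (compare [7]). This region contributes at most
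$$C\int_0^{\pi/2}\theta^{3-2s}d\theta\;\|g\|_Z\|\rho h\|_{L^1}\|\rho\Phi\|\lesssim\|g\|_Z\|h\|_X\|\phi\|_Y.\qquad∎$$

### 3.3. The trapping argument

Move the time origin to an arbitrary positive time, so that $f\in C^1([0,1];\mathcal S)$. Let $\partial$ be a coordinate derivative. For $0<\delta\le1$, put
$$a_k(t)=(k+1)\frac{(\delta t)^{\nu k}}{(k!)^\nu},\qquad X_k=a_k\|\partial^kf\|_X,$$
and define $Y_k$ and $Z_k$ in the same way. Set $\mathcal E=\sum_{k=1}^NX_k^2$ and $\mathcal D=\sum_{k=1}^NY_k^2$. All constants below are independent of $N$ and $\delta$.

Interpolating $L^2$ between $H^s$ and $H^{s-1}$ gives $\|\partial h\|_Z\lesssim\|\partial h\|_Y^{1-s}\|h\|_Y^s$. Since $a_k/a_{k-1}\le2(\delta t/k)^\nu$ and $2s\nu\ge1$,
$$\frac kt Z_k^2\lesssim\delta\,(Y_k^2+Y_{k-1}^2). \tag{3.6}$$
Since $\nu\ge1$, subadditivity of the weight takes the form
$$\binom kj\frac{a_k}{a_ja_{k-j}}=\binom kj^{1-\nu}\frac{k+1}{(j+1)(k-j+1)}\le\frac1{j+1}+\frac1{k-j+1}. \tag{3.7}$$

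By translation invariance, $Q$ obeys the Leibniz rule. Hence
$$\frac12\frac d{dt}X_k^2=\frac{\nu k}tX_k^2+a_k^2\sum_{j=0}^k\binom kj\mathcal T(\partial^jf,\partial^{k-j}f,\partial^kf).$$
By Lemma 3, the term $j=0$ is at most $-cY_k^2+CZ_k^2$, and the term $j=k$ is at most $CZ_kY_k$. By Lemma 3 and (3.7), the remaining terms, summed over $k\le N$, are at most
$$C\sum_{k\le N}\sum_{0<j<k}\Big(\frac1{j+1}+\frac1{k-j+1}\Big)(X_jY_{k-j}+Y_jX_{k-j})Y_k\le C\mathcal E^{1/2}\mathcal D .$$
Here we used Young's convolution inequality and $(1/(j+1))_j\in\ell^2$. Using (3.6) and the boundedness of $Y_0$, we obtain
$$\mathcal E'+\big(c-C\delta-C\mathcal E^{1/2}\big)\mathcal D\le C\delta,\qquad\mathcal E(0)=0 .$$

Fix $\delta$ so small that $C\delta+C(2C\delta)^{1/2}\le c$. As long as $\mathcal E\le2C\delta$, the inequality gives $\mathcal E\le C\delta t$. By continuity, $\mathcal E\le C\delta$ on all of $[0,1]$.

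Since $N$ is arbitrary, $\|\partial^kf(t)\|\le C(\delta t)^{-\nu k}(k!)^\nu$ for all $k$ and each coordinate direction. Thus $f(t)\in G^\nu$ for $0<t\le1$. The time origin was arbitrary, so Theorem B follows. ∎

## 4. Proof of Theorem C

Put $\alpha=\gamma/2$, so that $0<\alpha<1-s\le\frac12$. In the variable $x=\sin^2(\theta/2)\in(0,\frac12]$, the measure $b\,d\sigma$ is a constant multiple of $\beta(x)\,dx\,d\omega/2\pi$, where
$$\beta(x)=[x(1-x)]^{-1-s}.$$
We absorb the constant by rescaling time.

### 4.1. An equation for the distribution of temperatures

Superpositions of Maxwellians are a classical tool when $\gamma=0$ [4]. To handle $\gamma>0$ we use an operator of Erdélyi–Kober type:
$$\mathcal G\psi(r)=m\psi(r)+c_\alpha\int_0^1\big(\psi(r)-\psi(\tau r)\big)\frac{\tau^{\alpha+1/2}}{(1-\tau)^{1+\alpha}}\,d\tau,$$
where $m=\Gamma(\frac32+\alpha)/\Gamma(\frac32)$ and $c_\alpha=\alpha/\Gamma(1-\alpha)$. The beta integral gives
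$$\mathcal Gr^n=\frac{\Gamma(n+\frac32+\alpha)}{\Gamma(n+\frac32)}\,r^n. \tag{4.1}$$
This ratio equals $\int|u|^{2n+\gamma}M_1\big/\int|u|^{2n}M_1$. Comparing power series, we find
$$\int|u|^\gamma M_1(u)e^{-i\sqrt r\,u\cdot\xi}\,du=\mathcal G\big[e^{-(\cdot)|\xi|^2/4}\big](r). \tag{4.2}$$
For $r>0$ and $g(r)=r_+^{\alpha+1/2}\psi(r)$, a change of variables and the beta integral also give
$$\mathcal G\psi(r)=c_\alpha r^{-1/2}\int_0^\infty\frac{g(r)-g(r-h)}{h^{1+\alpha}}\,dh. \tag{4.3}$$

For $T_1,T_2\in[0,1]$, put
$$S=T_1+T_2,\quad T_*=\frac{T_1T_2}S,\quad r_i=T_i-T_*=\frac{T_i^2}S,\quad r(x)=(1-x)r_2+xr_1,$$
extended by continuity to $S=0$. Given $\varphi$ on $[0,1]$, let $\psi(r)=\varphi(T_*+r)$ and define
$$A\varphi(T_1,T_2)=\frac{S^\alpha}2\int_0^1\beta(x)\Big[\mathcal G\psi(r(x))-(1-x)\mathcal G\psi(r_2)-x\,\mathcal G\psi(r_1)\Big]dx. \tag{4.4}$$

Fix $\kappa\in(s+\alpha,1)$. For $r,r'$ between $r_1$ and $r_2$,
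$$|\psi(r)-\psi(\tau r)-\psi(r')+\psi(\tau r')|\le2\|\varphi\|_{C^\kappa}\min(|r-r'|,1-\tau)^\kappa .$$
So $\mathcal G\psi$ is Hölder continuous of order $\kappa-\alpha>s$. It follows that $A\varphi$ is continuous and symmetric on $[0,1]^2$, and
$$|A\varphi|\le C\|\varphi\|_{C^\kappa}. \tag{4.5}$$
By (4.1),
$$A1=AT=0,\qquad A(T^2)=-cS^\alpha(T_1-T_2)^2\quad\text{with }c>0. \tag{4.6}$$

**Lemma 4.** Let $\varphi_\xi(T)=\hat M_T(\xi)=e^{-T|\xi|^2/4}$. For $T_1,T_2>0$, the Fourier transform of $\frac12[Q(M_{T_1},M_{T_2})+Q(M_{T_2},M_{T_1})]$ is $A\varphi_\xi(T_1,T_2)$.

*Proof.* Let $v$ and $v_*$ be independent, with densities $M_{T_2}$ and $M_{T_1}$. Then $u=v-v_*$ and $V=(T_1v+T_2v_*)/S$ are independent, with densities $M_S$ and $M_{T_*}$. We have
$$v'-V=\Big(\frac{T_2}S-\frac12\Big)u+\frac{|u|}2\sigma,\qquad|v'-V|^2=\frac{|u|^2r(x)}S .$$
For fixed $\theta$ and uniformly distributed $\omega$, the vector $v'-V$ is independent of $V$, and its direction is uniform given $|u|$. By (4.2), with $\psi(r)=\varphi_\xi(T_*+r)$,
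$$\mathbb E\big[|u|^\gamma e^{-iv'\cdot\xi}\big]=S^\alpha\mathcal G\psi(r(x)).$$
For $v_*'$ the same formula holds with $r(1-x)$. The symmetric weak form of $Q$ therefore gives
$$\frac{S^\alpha}2\int_0^{1/2}\beta(x)\big[\mathcal G\psi(r(x))+\mathcal G\psi(r(1-x))-\mathcal G\psi(r_2)-\mathcal G\psi(r_1)\big]dx. \tag{4.7}$$
This equals (4.4), for any $\psi$, because $\beta(x)=\beta(1-x)$. ∎

We will solve
$$\frac d{dt}\int\varphi\,d\mu_t=\iint A\varphi\,d\mu_t\,d\mu_t\qquad(\varphi\in C^2[0,1]) \tag{4.8}$$
in the class of probability measures on $[0,1]$.

### 4.2. A maximum principle

**Lemma 5.** Let $0\le T_1\le T_2\le1$. If $\varphi\ge0$ is Lipschitz and $\varphi(T_1)=\varphi(T_2)=0$, then
$$A\varphi(T_1,T_2)\ge c\,(T_2-T_1)^3\int_{T_*}^{T_1}(T-T_*)\varphi(T)\,dT\ \ge0 .$$

*Proof.* The case $T_1=T_2$ is trivial, so let $T_1<T_2$. Mollifications of $(\varphi-\varepsilon)_+$ approximate $\varphi$ in $C^\kappa$. By (4.5), we may assume that $\varphi$ is smooth and vanishes near $T_1$ and $T_2$. The part of $\varphi$ above $T_2$ contributes nothing. By linearity, two cases remain.

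*Case 1: $\varphi$ is supported in $[0,T_1)$.* For $r_1\le r\le r_2$,
$$\mathcal G\psi(r)=-c_\alpha\int_0^{r_1}y^{\alpha+1/2}\psi(y)\,r^{-1/2}(r-y)^{-1-\alpha}\,dy .$$
The function $r\mapsto r^{-1/2}(r-y)^{-1-\alpha}$ has second derivative at least $2$ on $(y,1]$. Hence the bracket in (4.4) is at least
$$c_\alpha x(1-x)(T_2-T_1)^2\int_0^{r_1} y^{\alpha+1/2}\psi(y)\,dy.$$
Since $y^{\alpha+1/2}\ge y$ and $S^\alpha\ge T_2-T_1$, the stated bound follows.

*Case 2: $\varphi$ is supported in $(T_1,T_2)$.* We must show $A\varphi\ge0$. With $g$ as in (4.3), let $\tilde g(x)=g(r(x))$. This is a nonnegative element of $C_c^\infty(0,1)$. Set
$$U(x)=c_\alpha\int_0^\infty\frac{\tilde g(x)-\tilde g(x+h)}{h^{1+\alpha}}dh=-\frac1{\Gamma(1-\alpha)}\int_x^\infty\frac{\tilde g'(y)}{(y-x)^{\alpha}}dy .$$
The function $U$ is smooth, vanishes for $x\ge x_1$ with some $x_1<1$, and satisfies $U(0)\le0$.

Let $\lambda=1-r_1/r_2\in(0,1]$. By (4.3) and $\mathcal G\psi(r_1)=0$, the number $A\varphi$ is a positive multiple of
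$$J=\int_0^1\beta(x)\big[(1-\lambda x)^{-1/2}U(x)-(1-x)U(0)\big]dx .$$
Expand $(1-x)^{-1-s}(1-\lambda x)^{-1/2}=1+\sum_{n\ge1}d_nx^n$. All $d_n$ are nonnegative, and the series converges uniformly on $[0,x_1]$. Thus
$$J=\int_0^\infty\frac{U(x)-U(0)}{x^{1+s}}dx+\sum_{n\ge1}d_n\int_0^\infty x^{n-s-1}U(x)\,dx-U(0)\,\Omega, \tag{4.9}$$
where, by analytic continuation of the beta integral,
$$\Omega=\int_0^\infty\frac{(1-x)^{-s}1_{x<1}-1}{x^{1+s}}dx=\frac{\Gamma(-s)\Gamma(1-s)}{\Gamma(1-2s)} .$$
We have $\Omega>0$ for $s>\frac12$, and $\Omega=0$ for $s=\frac12$. So the last term of (4.9) is nonnegative.

For $\operatorname{Re}z>0$, Fubini's theorem and an integration by parts give
$$\int_0^\infty x^{z-1}U(x)\,dx=\frac{\Gamma(z)}{\Gamma(z-\alpha)}\int_0^1y^{z-\alpha-1}\tilde g(y)\,dy .$$
At $z=n-s$ with $n\ge1$ this is nonnegative, because $n-s>\alpha$.

By analytic continuation, the formula holds for $-1<\operatorname{Re}z<0$ with $U-U(0)$ in place of $U$. At $z=-s$, both $\Gamma(-s)$ and $\Gamma(-s-\alpha)$ are negative, since $s+\alpha<1$. So the first term of (4.9) is nonnegative as well, and $J\ge0$. ∎

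### 4.3. Construction of the solution

**Lemma 6.** Equation (4.8) has a global, weakly continuous solution in probability measures on $[0,1]$ with initial value $\mu_0$.

*Proof.* We use a version of Nagumo's invariance argument. The set $K$ of probability measures on $[0,1]$ is a compact convex subset of the Hilbert space $H=(H^2(0,1))^*$. Define $\mathcal V:K\to H$ by $\langle\mathcal V(\mu),\varphi\rangle=\iint A\varphi\,d\mu\,d\mu$. This map is uniformly continuous, by (4.5) and the compactness of the embedding $H^2\subset C^\kappa$.

Let $p$ be an outer normal to $K$ at $\mu$, meaning $(p,\mu'-\mu)_H\le0$ for all $\mu'\in K$. Represent the functional $(p,\cdot)_H$ by $\varphi\in H^2$. Then $\varphi=\max\varphi$ on $\operatorname{supp}\mu$. Apply Lemma 5 to $\max\varphi-\varphi$ and use $A1=0$. This gives $(p,\mathcal V(\mu))_H\le0$.

For a step size $h>0$, start from $\mu^0=\mu_0$ and let $\mu^{n+1}$ be the point of $K$ nearest to $\mu^n+h\mathcal V(\mu^n)$. Then $\|\mu^{n+1}-\mu^n\|_H\le Ch$. The vector $p_n=\mu^n+h\mathcal V(\mu^n)-\mu^{n+1}$ is an outer normal at $\mu^{n+1}$. Hence
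$$\|p_n\|_H^2\le h\,(p_n,\mathcal V(\mu^n))_H\le h\,\big(p_n,\mathcal V(\mu^n)-\mathcal V(\mu^{n+1})\big)_H .$$
So $\|p_n\|_H=o(h)$ uniformly in $n$. By Arzelà–Ascoli, a subsequence of the polygonal interpolants converges to a solution of $\dot\mu=\mathcal V(\mu)$ in $K$. ∎

**Lemma 7.** For every $k\ge1$, $\int T^{-k}d\mu_t\le e^{C_kt}\int T^{-k}d\mu_0$.

*Proof.* Take $\varphi=(T+\varepsilon)^{-k}$ and $T_1\le T_2$. Put $\eta=T_*+\varepsilon$. Then $\mathcal G\psi(r)=\eta^{-k}\Psi(r/\eta)$, where $\Psi=\mathcal G[(1+\cdot)^{-k}]\in C^1[0,\infty)$.

The operator $\mathcal G$ commutes with $r\partial_r$, and $|\mathcal G\chi|\lesssim\sup|\chi|+\sup|r\chi'|$. Therefore $(1+r)|\Psi'(r)|$ is bounded. We also have
$$\Psi(0)=m,\qquad \Psi'(0)<0,\qquad \Psi(r)\le m(1+r)^{-k}.$$
Consequently there is $\delta>0$ such that $\Psi(r')\le\Psi(r)$ whenever $r\le\delta$ and $r'\ge r$.

Let $q_i=r_i/\eta$ and $L=q_2-q_1$. The bracket in (4.7) is $\eta^{-k}$ times
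$$[\Psi(q_2-xL)-\Psi(q_2)]+[\Psi(q_1+xL)-\Psi(q_1)] .$$
The first difference is $O(x)$, since $L\le q_2$ and $x\le\frac12$. The second is nonpositive if $q_1\le\delta$. If $q_1>\delta$, then $q_1q_2=T_*^2/\eta^2\le1$ gives $L\le1/\delta$, and the second difference is $O(x)$.

Since $T_*\ge T_1/2$, we obtain $A\varphi\le C_k(\varphi(T_1)+\varphi(T_2))$ uniformly in $\varepsilon$. Apply Gronwall's inequality and let $\varepsilon\to0$. ∎

In particular $\mu_t(\{0\})=0$. Define
$$f(t)=\int M_T\,d\mu_t(T).$$
By Lemma 7, $f$ is continuous with values in $\mathcal S$. Lemma 4 and (4.8) give $\partial_t\hat f=\widehat{Q(f,f)}$. So $f\in C^1([0,\infty);\mathcal S)$ is a classical solution, and it conserves mass, momentum and energy.

The mean of $\mu_t$ is constant by (4.6), so $f$ has a Gaussian lower bound. Thus $|\log f|\lesssim\langle v\rangle^2$ locally in time, which justifies the usual proof of the $H$-theorem. Hence $f$ is also a weak solution.

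### 4.4. The cascade to zero temperature

By Lemma 5, two distinct nearby temperatures produce temperatures about half as large. We now quantify this and iterate it.

**Lemma 8.** Let $I=[z-h,z+h]$, and let $J_1,J_2\subset(0,1]$ be intervals such that
$$T_2-T_1\ge h\quad\text{and}\quad I\subset[T_*,T_1]\qquad\text{for all }(T_1,T_2)\in J_1\times J_2 .$$
Suppose $\mu_t(J_1),\mu_t(J_2)\ge p$ for $t\in[t',t'']$. Then, for $0<\ell\le h/2$,
$$\mu_t(I)\ge2c_1\ell^6p^2-2e^{-h/\ell}\qquad(t'+\ell\le t\le t''),$$
where $c_1\in(0,1)$ depends only on $s$ and $\gamma$.

*Proof.* Let $\varphi(T)=\operatorname{sech}((T-z)/\ell)$, so that $|\varphi'|\le\varphi/\ell$. For arbitrary $T_1,T_2\in[0,1]$, put
$$\zeta(T)=\big(1-\operatorname{dist}(T,\{T_1,T_2\})/\ell\big)_+.$$
The Lipschitz norm of $\varphi\zeta$ is at most $C\ell^{-1}(\varphi(T_1)+\varphi(T_2))$. By (4.5), the same bound holds for $|A(\varphi\zeta)(T_1,T_2)|$.

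By Lemma 5, $A(\varphi(1-\zeta))(T_1,T_2)\ge0$. On $J_1\times J_2$ it is at least $c\ell^5$. Indeed, for $|T-z|\le\ell$ we then have $\zeta=0$, $\varphi\ge\frac12$ and $T-T_*\ge\ell$.

Hence $y(t)=\int\varphi\,d\mu_t$ satisfies
$$y'\ge-C\ell^{-1}y+c\ell^5p^2.$$
Integrating over a time interval of length $\ell$ gives $y\ge2c_1\ell^6p^2$. Finally, $y\le\mu_t(I)+2e^{-h/\ell}$. ∎

**The first step.** Fix $\bar t>0$. By (4.6), the variance of $\mu_t$ satisfies $\operatorname{Var}'\ge-C\operatorname{Var}$, so it stays positive. Thus $\operatorname{supp}\mu_{\bar t}$ contains two points $0<a<a'$.

Choose $z_0$ in the interval $(aa'/(a+a'),\,a)$. Then choose $0<h_0<\min(z_0/9,\,a'-a)$ so small that $[z_0-h_0,z_0+5h_0]$ lies in this open interval. Define
$$h_n=4^{-n}h_0,\qquad z_{n+1}=\tfrac12z_n+2h_n,\qquad I_n=[z_n-h_n,z_n+h_n],\qquad I_n'=I_n+4h_n .$$
By induction, $z_n\ge9h_n$ and $z_n+8h_n=2^{-n}(z_0+8h_0)$. In particular, $I_n\subset(0,2^{1-n}]$.

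By weak continuity, small neighbourhoods $J_1,J_2$ of $a,a'$ have mass bounded below for $t$ near $\bar t$. Apply Lemma 8 to $I_0$ and $I_0'$ with $\ell$ small. This gives $t_0<\bar t$ and $p_0\in(0,1)$ such that $\mu_t(I_0),\mu_t(I_0')\ge p_0$ on $[t_0,\bar t]$.

**The iteration.** For $T_1\in I_n$ and $T_2\in I_n'$ we have $T_2-T_1\ge2h_n$, and
$$T_*\le\frac{T_1+T_2}4\le\frac{z_n}2+\frac32h_n\le z_{n+1}-h_{n+1},\qquad z_{n+1}+5h_{n+1}\le z_n-h_n\le T_1 .$$
So Lemma 8 applies with $J_1=I_n$ and $J_2=I_n'$, and with either $I_{n+1}$ or $I'_{n+1}$ as the target.

Set $\ell_n=\varepsilon16^{-n}$ and $p_{n+1}=c_1\ell_n^6p_n^2$. Taking logarithms and summing gives
$$p_n\ge(c_2\varepsilon^6)^{2^n},\qquad c_2=2^{-24}c_1p_0 .$$
Choose $\varepsilon>0$ so small that $\varepsilon\le h_0/8$, that $2\varepsilon<\bar t-t_0$, and that
$$2e^{-h_{n+1}/\ell_n}=2\exp(-4^{n-1}h_0/\varepsilon)\le(c_2\varepsilon^6)^{2^{n+1}}\qquad\text{for all }n\ge0 .$$
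This is possible because $4^n\ge2^n$ and $\varepsilon\log(1/\varepsilon)\to0$.

With this choice, the lower bound in Lemma 8 at step $n$ is at least $2p_{n+1}-p_{n+1}=p_{n+1}$. By induction,
$$\mu_t(I_n),\ \mu_t(I_n')\ge p_n\qquad\text{for }t_0+\sum_{j<n}\ell_j\le t\le\bar t .$$
Since $\sum_j\ell_j<\bar t-t_0$, this includes $t=\bar t$ for every $n$. Hence
$$\mu_{\bar t}\big((0,2^{1-n}]\big)\ge e^{-C2^n}\qquad(n\ge0).$$

**Conclusion.** Given $\xi$, choose $n$ with $2^n\le\langle\xi\rangle<2^{n+1}$. Then
$$\hat f(\bar t,\xi)=\int e^{-T|\xi|^2/4}d\mu_{\bar t}(T)\ge\exp\big(-C2^n-2^{-n-1}|\xi|^2\big)\ge e^{-(C+1)\langle\xi\rangle}.$$
This excludes $G^\nu$ for every $\nu<1$. It also gives
$$|\partial_1^{2k}f(\bar t,0)|=(2\pi)^{-3}\int\xi_1^{2k}\hat f(\bar t,\xi)\,d\xi\ge c^{2k+1}(2k)! ,$$
so the Taylor series of $f(\bar t)$ at the origin has a finite radius of convergence. This proves Theorem C. ∎

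## References

1. R. Alexandre, L. Desvillettes, C. Villani, B. Wennberg, *Entropy dissipation and long-range interactions*, Arch. Ration. Mech. Anal. 152 (2000), 327–355.
2. R. Alexandre, Y. Morimoto, S. Ukai, C.-J. Xu, T. Yang, *Smoothing effect of weak solutions for the spatially homogeneous Boltzmann equation without angular cutoff*, Kyoto J. Math. 52 (2012); arXiv:1104.5648. Numbering follows the arXiv version.
3. J.-M. Barbaroux, D. Hundertmark, T. Ried, S. Vugalter, *Gevrey smoothing for weak solutions of the fully nonlinear homogeneous Boltzmann and Kac equations without cutoff for Maxwellian molecules*, Arch. Ration. Mech. Anal. 225 (2017); arXiv:1509.01444.
4. A. V. Bobylev, *The theory of the nonlinear spatially uniform Boltzmann equation for Maxwell molecules*, Soviet Sci. Rev. C Math. Phys. 7 (1988), 111–233.
5. J.-L. Chen, W.-X. Li, C.-J. Xu, *Sharp regularization effect for the non-cutoff Boltzmann equation with hard potentials*, arXiv:2305.02861.
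6. L. Desvillettes, G. Furioli, E. Terraneo, *Propagation of Gevrey regularity for solutions of the Boltzmann equation for Maxwellian molecules*, Trans. Amer. Math. Soc. 361 (2009), 1731–1747.
7. L. Desvillettes, C. Mouhot, *About $L^p$ estimates for the spatially homogeneous Boltzmann equation*, Ann. Inst. H. Poincaré Anal. Non Linéaire 22 (2005).
8. M. B. Erdoğan, D. Hundertmark, Y.-R. Lee, *Exponential decay of dispersion managed solitons for vanishing average dispersion*, Math. Res. Lett. 18 (2011).
9. L.-B. He, J. Ji, *Regularity estimates for the non-cutoff soft potential Boltzmann equation with typical rough and slowly decaying data*, arXiv:2305.05856.
10. L.-B. He, J. Ji, W.-X. Li, *On the Boltzmann equation with soft potentials: existence, uniqueness and smoothing effect of mild solutions*, arXiv:2410.13205.
11. W.-X. Li, L. Liu, H. Wang, *On the radius of analyticity and Gevrey regularity for the Boltzmann equation*, arXiv:2601.13560.
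12. Y. Morimoto, S. Ukai, *Gevrey smoothing effect of solutions for spatially homogeneous nonlinear Boltzmann equation without angular cutoff*, J. Pseudo-Differ. Oper. Appl. 1 (2010), 139–159.
13. T.-F. Zhang, Z. Yin, *Gevrey regularity of spatially homogeneous Boltzmann equation without cutoff*, arXiv:1201.2048.
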